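\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Cube roots and square roots as Seshadri constants of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
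\section{Introduction}

Our aim is to determine which quadratic and cubic irrationalities occur
as Seshadri constants of abelian varieties. Let $A$ be a complex abelian
variety and $L$ an ample divisor on it. If $E$ is the exceptional divisor
in the blow-up of $A$ at the origin, then the \emph{Seshadri constant} of
$(A,L)$ is
$$
   \eps(A,L)=\max\{\,t\mid L-tE\text{ is nef}\,\}
   =\inf_\Gamma\frac{L\cdot\Gamma}{\mult_0\Gamma}\ ,
$$
where $\Gamma$ runs through the irreducible curves containing $0$. Every
irreducible subvariety $V\ni0$ of dimension $r\ge1$ gives a bound
$$
   \eps(A,L)\le\sqrt[r]{\frac{L^r\cdot V}{\mult_0V}}\ , \eqno(*)
$$
and by the Nakai--Moishezon criterion of Campana and Peternell \cite{CP}
equality holds for some $V$. So a Seshadri constant is always a root of a
rational number.

Bauer and Szemberg showed in the appendix of \cite{Bau} that on abelian
surfaces no irrational roots occur: whenever $\sqrt{L^2}$ is irrational,
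Pell's equation produces a curve which gives a better bound. The
rationality question in higher dimension is left open in \cite{Bau}. The
values found afterwards for principally polarized threefolds \cite{BS}
and for certain Jacobians \cite{Deb} are rational.

Outside of abelian varieties the situation has changed recently.
Irrational Seshadri constants were found on rational surfaces by Laface
and Ugaglia \cite{LU} and by Malara, Merta, Szpond and Zieli\'nski
\cite{MMSZ}, and on K3 surfaces and surfaces of general type by Rollenske
\cite{Rol}. Nagata's conjecture, and its analogue for many very general
points on an arbitrary variety, were proved in \cite{OAI1,OAI2}. These
results rest on the freedom to move the points into convenient positions.
On an abelian variety all points are alike, and each is the centre of a
symmetry, which is exactly what forces rationality in dimension two.
Nevertheless we have:

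\begin{introthm}\label{main}
Let $r\in\{2,3\}$, and let $q$ be a positive rational number. There is a
rational number $c>0$ such that in every sufficiently large dimension
there exists a principally polarized abelian variety $(A,\Theta)$ with
$$
   \eps(A,\Theta)=c\cdot\sqrt[r]{q}\ .
$$
\end{introthm}

When the cube root is irrational, equality in $(*)$ is attained neither
by a curve nor by a surface. A positive real number with a rational power
has degree equal to the least exponent of such a power. So the theorem
gives a complete answer up to degree three:

\begin{introcor}
A real number field of degree at most three is generated by the Seshadri
constant of a polarized abelian variety if and only if it is $\bbQ$, a
quadratic field, or a pure cubic field.
\end{introcor}

Theorem \ref{main} is deduced from the following more explicit statement.

\begin{introthm}\label{explicit}
Let $n\in\{1,2\}$, let $m\ge10^4$ be divisible by $24$, and let $d$ be a
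positive integer such that
$$
   \eps=\Bigl(\frac{(n+1)d}{m}\Bigr)^{\frac1{n+1}}
$$
is irrational and $0.99\le\eps<1$. Then there is an abelian variety $A$ of
dimension $\frac m2+n+1$ with an ample $\bbQ$-divisor $L$ such that
$\eps(A,L)=\eps$.
\end{introthm}

The variety $A$ is an extension of a Prym variety $P$ by an abelian
variety $F$ of dimension $n$. Its Seshadri constant is computed by the
preimage of the Abel--Prym curve. In the spirit of the bounds for
Jacobians and Prym varieties in \cite{Laz,Bau}, we first show that this
curve computes the Seshadri constant of $P$, and does so by a wide margin:

\begin{introthm}\label{prymintro}
Let $P\subset JC$ be the Prym variety of a double covering $C\to D$ of a
curve of genus two with $m\ge10^4$ branch points, polarized by the
restriction $\Theta$ of the theta divisor. Then
$$
   \eps(P,\Theta)=2+\frac4m\ .
$$
This value is attained by the Abel--Prym curve. Every other irreducible
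curve $V\subset P$ satisfies $\Theta\cdot V\ge3.8\,\mult_0V$.
\end{introthm}

The preimage of the Abel--Prym curve has $m$ branches at the origin of
$A$. On its normalization the one-point problem becomes a problem about
$m$ points, and the branch points of the covering supply moduli. In the
direction of $F$, however, the points are confined to half-periods, so
that the theorems on very general points do not apply. In Section
\ref{sec nagata} we prove a statement of Nagata type for such constrained
points. It uses the central device of \cite{OAI1} (see also
\cite{Eck,Tev}), in which theta functions on a degenerating elliptic curve
shear a Newton polytope by an arbitrary real amount. In Section
\ref{sec ext} we exclude all other curves on $A$ by approximating
non-algebraic tori and applying the theorem of Demailly and P\u aun
\cite{DP}. This use of non-algebraic tori is borrowed from work on
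symplectic packings \cite{LMS,EV}. Finally, Bauer's lower bound for very
general abelian varieties lets us pass to principal polarizations.

Our examples are not simple, and they have large dimension; the numerical
constants are not optimized. We do not decide whether irrational values
occur on abelian threefolds, whether algebraic degrees above three occur,
or whether $\eps(A,L)=\sqrt[g]{L^g}$ for very general $(A,L)$ of large
dimension $g$.

\medskip\noindent
\emph{Notation and Conventions.}
The ground field is $\bbC$. A class and its pullback to a blow-up are
denoted by the same letter. \emph{Very general} means outside a countable
union of proper closed analytic subsets. Projective bundles parametrize
quotients of rank one.


\section{Curves on ramified Prym varieties}\label{sec prym}

In this section we prove Theorem \ref{prymintro} in a more precise form.
Let $f:C\to D$ be a double covering of a curve of genus two, with
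involution $\sigma$ and ramification points $w_1,\dots,w_m$, where
$m\ge10^4$. The curve $C$ has genus $g=\frac m2+3$, and the Prym variety
$P=(1-\sigma)JC$ has dimension $\frac m2+1$. Consider the Abel--Prym map
$$
   \iota:C\longrightarrow P,\qquad p\longmapsto\cO_C(p-\sigma p)\ .
$$
Write $f_*\cO_C=\cO_D\oplus\eta^{-1}$, so that $\deg\eta=\frac m2$. The
$1$-forms on $P$ pull back under $\iota$ to the anti-invariant forms on
$C$, which are the sections of $K_C=f^*(K_D\otimes\eta)$ coming from $D$.
They have no common zero, so $\iota$ is an immersion. By the
Castelnuovo--Severi inequality $C$ is not hyperelliptic. Hence $\iota$
maps $w_1,\dots,w_m$ to $0$ and identifies no other points. In particular
$\mult_0\iota(C)=m$.

\begin{theorem}\label{prym}
One has $\Theta\cdot\iota(C)=2m+4$. For an irreducible curve $V\subset P$
through $0$ the following hold.
\begin{itemize}
\item[\rm(a)]
   If $\Theta\cdot V<3.8\,\mult_0V$, then $V=\iota(C)$.
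\item[\rm(b)]
   If $\Theta\cdot V<7\mult_0V$, then
   $V\subset[b_1]\iota(C)+[b_2]\iota(C)+[b_3]\iota(C)$ for some integers
   $0\le b_i\le8$, where $[b]$ denotes multiplication by $b$.
\end{itemize}
\end{theorem}

\begin{proof}
The degree of $\iota(C)$ is computed in \eqref{Qiota} below. Suppose that
$\Theta\cdot V<7\mult_0V$. Let $T_0$ be a line bundle of degree $8$ on $D$,
and put $T=f^*T_0$. Since $\deg\eta>8$, we have $|T|=f^*|T_0|$ and
$h^0(T)=7$. For an effective divisor $G$ of degree $g-17$, the theta
divisor
$$
   \{\,x\in JC\mid h^0(T(G)\otimes x)>0\,\}
$$
has multiplicity at least $7$ at the origin, by Riemann's singularity
theorem. It therefore contains $V$. If $h^0(T\otimes x)=0$, then also
$h^0(T(G)\otimes x)=0$ for general $G$. So $h^0(T\otimes x)>0$ for all
$x\in V$.

Consequently there are a smooth irreducible projective curve $Y$, a finite
map $x:Y\to V$ and maps $r_1,\dots,r_{16}:Y\to C$ with
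$\sum r_j(v)\in|T\otimes x(v)|$ for all $v\in Y$. Remove pairs of maps of
the form $r,\sigma r$ from this list as long as possible. What remains is
a sum $\sum_{i=1}^sc_ip_i$ with $c_i>0$ and $\sum c_i\le16$, in which the
maps $q_i=f\circ p_i$ are pairwise distinct. If $p_i$ is constant with
value a ramification point, then $c_i=1$. As $\sigma$ fixes $T$ and acts
as $-1$ on $P$, we have
\begin{equation}\label{twox}
   2x=\sum_{i=1}^sc_i\,(\iota\circ p_i)\ .
\end{equation}
Put $d_i=\deg p_i\ge0$. Let $e_v$ be the multiplicity of $v$ in the scheme
$x^{-1}(0)$, so that
$$
   \frac{\Theta\cdot V}{\mult_0V}=\frac{\deg x^*\Theta}{\sum_ve_v}\ .
$$
Call $v$ \emph{separated} if the points $q_i(v)$ are pairwise distinct. If
no zero of $x$ is separated, then by Lemma \ref{estimates} below the
quotient is at least $(2m-176)/720>7$. So $x$ has a separated zero.

At every separated zero $v$ the divisor $\sum c_ip_i(v)$ is a pullback
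from $D$. Thus each $p_i(v)$ is a ramification point, and each $c_i=2b_i$
is even. In particular no $p_i$ is constant. The map
$x-\sum b_i(\iota\circ p_i)$ is constant by \eqref{twox} and vanishes at
$v$, hence $x=\sum b_i(\iota\circ p_i)$. By Lemma \ref{estimates}(c) the
separated zeros contribute at most $m\cdot\min d_i\le\frac ms\sum d_i$ to
$\sum e_v$. Parts (a) and (b) of the lemma now give
$$
   \frac{\Theta\cdot V}{\mult_0V}\ge
   \frac{2m-176}{m/s+180}\cdot\frac{\sum b_i^2d_i}{\sum d_i}\ .
$$
For $m\ge10^4$ the right-hand side exceeds $7$ if $s\ge4$. It exceeds
$3.8$ unless $s=1$ and $b_1=1$. Both assertions follow.
\end{proof}

\begin{lemma}\label{estimates}
In the situation of \eqref{twox} one has:
\begin{itemize}
\item[\rm(a)] $4\deg x^*\Theta\ge(2m-176)\sum c_i^2d_i$.
\item[\rm(b)] The sum of the $e_v$ over all points $v$ which are not
   separated is at most $180\sum d_i$.
\item[\rm(c)] If $v$ is separated and $p_i$ is not constant, then $e_v$ is
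   at most the local degree $\deg_vp_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For distinct maps $p,p'$ from $Y$ to a smooth curve, let $I_v(p,p')$ be
the intersection multiplicity of their graphs over $v$, and put
$I=\sum_vI_v$. The function $Q(u)=\deg u^*\Theta$ is a non-negative
quadratic form on the group of maps $u:Y\to JC$. For $p,p':Y\to C$ we have
$Q(p)=g\deg p$. The pullback of $\Theta$ under the difference map
$C\times C\to JC$ is numerically the diagonal plus $g-1$ fibres of each
projection. Hence, for $p\ne p'$,
$$
   Q(p-p')=(g-1)(\deg p+\deg p')+I(p,p')\ .
$$
In terms of the associated bilinear form this reads
$2\langle p,p'\rangle=\deg p+\deg p'-I(p,p')$. We obtain
\begin{equation}\label{Qiota}
   Q(\iota\circ p)=(2g-2+m)\deg p=(2m+4)\deg p
\end{equation}
and, for $i\ne j$,
$$
   |\langle\iota\circ p_i,\iota\circ p_j\rangle|
   =|I(p_i,\sigma p_j)-I(p_i,p_j)|\le I(q_i,q_j)\ .
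$$
The same formulas on the curve $D$, together with $Q(q_i+q_j)\ge0$, show
that
\begin{equation}\label{coinc}
   I(q_i,q_j)\le3(\deg q_i+\deg q_j)=6(d_i+d_j)\ .
\end{equation}
Since $\sum_{j\ne i}c_j\le15$, we conclude that
$$
   4Q(x)\ge(2m+4)\sum_ic_i^2d_i-12\sum_{i<j}c_ic_j(d_i+d_j)
   \ge(2m-176)\sum_ic_i^2d_i\ .
$$

(b), (c) We claim that for non-constant $p_i$ and every $v$
\begin{equation}\label{local}
   e_v\le\deg_vp_i+\sum_{j\ne i}I_v(q_i,q_j)\ .
\end{equation}
By \eqref{twox} the form $\sum c_jp_j^*\omega$ vanishes at $v$ to order at
least $e_v-1$ for every $\omega\in H^0(K_D\otimes\eta)$. By linearity the
same holds for $\omega\in H^0(K_D\otimes\eta)\otimes\cO_{Y,v}$. Now
$H^0(K_D\otimes\eta)$ surjects onto the sections over any divisor of degree
at most $16$. By Nakayama's lemma we can therefore choose $\omega$ so that
it vanishes on the graphs of the $q_j$ with $j\ne i$, and has order exactly
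$\sum_{j\ne i}I_v(q_i,q_j)$ on the graph of $q_i$. For this choice the
order of $\sum c_jp_j^*\omega$ is
$\deg_vp_i-1+\sum_{j\ne i}I_v(q_i,q_j)$. This proves \eqref{local}, and
with it (c).

Suppose that $q_i(v)=q_j(v)$ with $i\ne j$. We may assume
$\deg_vq_i\le\deg_vq_j$, where constant maps have infinite local degree.
Then $p_i$ is not constant, and $\deg_vp_i\le\deg_vq_i\le I_v(q_i,q_j)$. So
by \eqref{local} and \eqref{coinc} the sum in (b) is at most
$2\sum_{i<j}I(q_i,q_j)\le180\sum d_i$.
\end{proof}

\begin{corollary}\label{subvar}
Put $u_1=2+\frac4m$, $u_2=u_3=3.8$, and $u_r=7$ for $r\ge4$. Every
irreducible subvariety $V\subset P$ of dimension $r\ge1$ satisfies
$$
   \Theta^r\cdot V\ge u_1\cdots u_r\cdot\mult_0V\ .
$$
\end{corollary}

\begin{proof}
For $r=1$ this is contained in the theorem. Let $r\ge2$ and $0\in V$. Let
$V'$ be a resolution of the blow-up of $V$ at $0$, and let $E$ be the
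pullback of the exceptional divisor. By the theorem, $\Theta-u_rE$ has
non-negative degree on every family of curves covering $V'$. By
\cite[Theorem 0.2]{BDPP} such a class is pseudo-effective. So for rational
$0<u<u_r$ the class $\Theta-uE$ is big, and it is represented by an
effective $\bbQ$-divisor $G$.

For a prime divisor $G'$ on $V'$ consider the number
$E\cdot(-E)^{r-2}\cdot G'$. It is at most zero if $G'$ lies over the
origin, and otherwise it is the multiplicity at $0$ of the push-forward of
$G'$ to $P$. Since $E\cdot(-E)^{r-2}\cdot G=u\mult_0V$, the push-forward
of $G$ is an effective cycle of dimension $r-1$ and multiplicity at least
$u\mult_0V$. Its degree is $\Theta^r\cdot V$, and the assertion follows by
induction.
\end{proof}

We will also need the known fact that \emph{$P$ is simple for a very
general covering}. Otherwise $H_1(P,\bbQ)$ would split into two orthogonal
Hodge substructures over the whole Teichm\"uller space. The codifferential
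of the period map is the multiplication of anti-invariant forms
\cite[Proposition 4.1]{LO}. So the product of a form from the first summand
with a form from the second would vanish, which is impossible.


\section{Points on horizontal sections}\label{sec nagata}

Let $X$ be a smooth projective variety of dimension $N\ge2$ with an ample
$\bbQ$-divisor $L$ and $m$ distinct marked points. Let $E$ be the sum of
the exceptional divisors over these points, and put
$$
   \mu(X,L)=\sup\{\,t\mid L-tE\text{ is big}\,\}\ .
$$
For $t<\mu(X,L)$ some multiple $kL$ has a non-zero section with
multiplicity at least $kt$ at all marked points. Conversely, such a section
shows that $\mu(X,L)\ge t$. In a smooth projective family, the existence of
an effective divisor with given numerical class and with multiplicities at
least a given number is a closed analytic condition. So over a connected
manifold $\mu$ takes its minimum at the very general point. We recall a
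standard fact.

\begin{lemma}\label{nef}
If $\mu(X,L)\le\eps:=\sqrt[N]{L^N/m}$, then $L-\eps E$ is nef.
\end{lemma}

\begin{proof}
Otherwise $(L-tE)\cdot\Gamma<0$ for some $t<\eps$ and some irreducible
curve $\Gamma$, which meets $E$ in a point $p$. Let $j\ge kt$. A section of
$kL-jE$ of order $\nu$ along $\Gamma$ gives a non-zero section of
$\Sym^\nu\Omega^1\otimes\cO(kL-jE)$ on the normalization of $\Gamma$. Hence
$\nu\ge ck$ for a constant $c>0$, and the restriction of the section to $E$
vanishes to this order at $p$. Therefore
$$
   h^0(kL-jE)-h^0(kL-(j+1)E)\le m\binom{j+N-1}{N-1}-c'k^{N-1}
$$
with a constant $c'>0$. Without the last term this inequality holds for all
$j\ge0$. Summing over $j$ shows that $L-\eps'E$ is big for some
$\eps'>\eps$, a contradiction.
\end{proof}

Let now $n\in\{1,2\}$, and let $d,m$ be positive integers such that $n+2$
divides $m$ and
\begin{equation}\label{range}
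   (n+1)d<m\le(n+2)(d-1)\ .
\end{equation}
We put $b=(n+1)d$ and $\eps=(b/m)^{1/(n+1)}<1$, and we assume that $\eps$
is irrational. Fix $n+2$ points of $\bbP^n$ in linearly general position,
and let $q_1,\dots,q_m$ be a list in which each of them appears $m/(n+2)$
times.

\begin{theorem}\label{nagata}
Let $(B,z_1,\dots,z_m)$ be a very general $m$-pointed curve of genus one.
Mark the points $(q_a,z_a)$ on $\bbP^n\times B$, and let $L$ be the sum of
the hyperplane class and $d$ fibres over $B$. Then
$\mu(\bbP^n\times B,L)\le\eps$.
\end{theorem}

\begin{proof}
Suppose not. Then there are integers $k$ and $\nu>k\eps$ such that for
\emph{every} $(B,z_1,\dots,z_m)$ some effective divisor in the numerical
class $kL$ has multiplicity at least $\nu$ at the marked points. Replacing
$(k,\nu)$ by $(lk+1,l\nu)$ with $l\gg0$, we may assume that such a divisor
exists in $|\cO(k)\boxtimes M|$ for every line bundle $M$ of degree $kd$
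on $B$.

\medskip\noindent
\emph{Step 1. Degeneration to a split bundle.}
Fix $B$, $M$, pairwise non-isomorphic line bundles $M_1,\dots,M_n$ of
degree $d$, and a point $o\in B$ with $M_i\not\cong\cO_B(d\cdot o)$ for all
$i$. Trivialize all line bundles near $o$. Put $U=H^0(\bbP^n,\cO(1))$, and
view the $q_a$ as linear forms on $U$. By Lemma \ref{section} below there
are sections $s_i\in U\otimes H^0(M_i)$ and distinct points $z_a$
arbitrarily close to $o$ with the following properties:
\begin{itemize}
\item[(i)] The map $s=(s_1,\dots,s_n)$ from $S=\bigoplus M_i^{-1}$ to
   $U\otimes\cO_B$ has rank $n$ everywhere.
\item[(ii)] The map $(s,z)\mapsto(s_i(q_a,z_a))_{i,a}\in\bbC^{nm}$
   vanishes at the given $(s,z)$ and is a submersion there.
\end{itemize}
The cokernel of $s$ is the line bundle $Q=M_1\otimes\dots\otimes M_n$. We
put $N_i=Q\otimes M_i$, which has degree $b$.

Let $u_1,\dots,u_m\in\bbC^n$ be arbitrary. By (ii) there is a holomorphic
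arc $(s(t),z(t))$ through $(s,z)$ with $s_i(t)(q_a,z_a(t))=t\,u_{ai}$. By
(i), for small $t$ the sheaves
$$
   \mathcal U_t=\coker\bigl((s(t),-t):S\longrightarrow
   (U\otimes\cO_B)\oplus S\bigr)
$$
form a family of vector bundles. The linear form $(q_a,u_a)$ vanishes on
the image of $S$ at $z_a(t)$, so it defines a point of
$\bbP(\mathcal U_t)$. For $t\ne0$ we have
$\bbP(\mathcal U_t)=\bbP^n\times B$, and this point is $(q_a,z_a(t))$. For
$t=0$ we have $\mathcal U_0=Q\oplus S$. By varying $u_a$ we obtain every
point over $z_a$ in the total space of $\bigoplus N_i$, which is an open
subset of $\bbP(\mathcal U_0)$.

Let $y_1,\dots,y_n$ be the fibre coordinates on $\bigoplus N_i$ near $o$,
and choose the points with $y=(1,\dots,1)$. By semicontinuity there is a
non-zero element
\begin{equation}\label{R}
   R=\sum_{|\alpha|\le k}c_\alpha(z)\,y^\alpha,\qquad
   c_\alpha\in H^0\Bigl(M\otimes Q^k\otimes
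   \bigotimes_iN_i^{-\alpha_i}\Bigr),
\end{equation}
of $H^0(\Sym^k\mathcal U_0\otimes M)$ with multiplicity at least $\nu$ at
these points. Expand $R=\sum R_\beta(z)(y-1)^\beta$. Then $R_\beta$
vanishes to order at least $\nu-|\beta|$ at each $z_a$. Now let the $z_a$
tend to $o$, and pass to a limit in the projective space of the sections
\eqref{R}. We obtain $R\ne0$ with
\begin{equation}\label{vanish}
   \ord_oR_\beta\ge m(\nu-|\beta|)\qquad\text{for all }\beta\ .
\end{equation}

\medskip\noindent
\emph{Step 2. Degeneration of the base.}
As in \cite{OAI1} we take $B=\bbC^*/\tau^\bbZ$ with $0<\tau<1$. For an
integer $r$ and a real number $c$, let $\cL(r,c)$ be the line bundle of
degree $r$ whose sections are the functions on $\bbC^*$ with
$h(z)=\tau^{-c}z^rh(\tau z)$. The pair $(r,c)$ is additive under tensor
products. For $r>0$ a basis of sections is given by
$$
   \sum_{l\in\bbZ}\tau^{\,l(j-c)+rl(l-1)/2}\,z^{j+lr},\qquad
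   j\in\bbZ,\quad c\le j<c+r\ .
$$
As $\tau\to0$ this series converges locally uniformly to $z^j$ if $j>c$,
and to $z^c+z^{c+r}$ if $j=c$. The bundle $\cL(0,c)$ has no sections unless
$c\in\bbZ$, and then $z^c$ is a basis. In all cases the limits are linearly
independent Laurent polynomials with exponents in $[c,c+r]$.

Choose the $M_i$ and $M$ so that
$$
   N_i=\cL(b,-b/\eps^i),\qquad M\otimes Q^k=\cL(kb,0)\ .
$$
For $n=2$ the number $\eps$ has degree three, so
$b/\eps^2-b/\eps\notin\bbZ$ and $M_1\not\cong M_2$. Use the trivializations
coming from $\bbC^*$, and choose admissible points $o$ which tend to $1$ as
$\tau\to0$. Normalize the coefficient vector of $R$ in the above bases to
have length one, and pass to a convergent subsequence. The limit is a
non-zero Laurent polynomial $R(y,z)$ which satisfies \eqref{vanish} at
$o=1$, and whose monomials $y^\alpha z^j$ satisfy
$$
   0\le j-\sum_i\frac{b\alpha_i}{\eps^i}\le(k-|\alpha|)\,b\ .
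$$
Lemma \ref{slice} below gives $\nu\le k\eps$, a contradiction.
\end{proof}

\begin{lemma}\label{section}
Given $B$, $M_i$ and $o$ as in Step 1, there are sections $s_i$ and
distinct points $z_a$ arbitrarily close to $o$ which satisfy {\rm(i)} and
{\rm(ii)}.
\end{lemma}

\begin{proof}
We first solve the problem on the affine line, with $H^0(M_i)$ replaced by
the polynomials of degree at most $d-1$ in a variable $\zeta$. Choose a
basis $x_0,\dots,x_n$ of $U$ such that $q_a=(1,\xi_a,\dots,\xi_a^n)$ with
$\xi_a\ne0,1$. Put $\gamma=(1+1/\zeta)^{d-1}$. The equation $\gamma=\xi_a$
has $d-1$ simple roots, so by \eqref{range} there are distinct $\zeta_a$
with $\gamma(\zeta_a)=\xi_a$. The polynomials
$$
   s_i=\zeta^{d-1}x_i-(\zeta+1)^{d-1}x_{i-1}
$$
then satisfy $s_i(q_a,\zeta_a)=0$.

Let us check the submersion property. Moving $\zeta_a$ changes the vector
$(s_i(q_a,\zeta_a))_i$ to first order by a non-zero multiple of
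$(\xi_a^{i-1})_i$. This settles the case $n=1$. For $n=2$ we must show that
the $m$ numbers $(\dot s_2-\xi_a\dot s_1)(q_a,\zeta_a)$ can be prescribed
arbitrarily by first-order variations $\dot s_1,\dot s_2$. They are the
values at the $\zeta_a$ of a function $\sum_{j=0}^3h_j\gamma^j$, where the
$h_j$ are arbitrary polynomials of degree at most $d-1$. Since
$\zeta^{d-1}$ and $(\zeta+1)^{d-1}$ are coprime, the products of these
functions with $\zeta^{3(d-1)}$ exhaust the polynomials of degree at most
$4(d-1)$. This suffices, as $m\le4(d-1)$.

We now transplant this solution to $B$. Let $z$ be a local coordinate
centred at $o$. Since $M_i\not\cong\cO_B(d\cdot o)$, the space $H^0(M_i)$
has a basis $e_{ij}=z^j+O(z^d)$, $0\le j<d$. For small $\delta\ne0$ put
$z=\delta\zeta$, and replace $\zeta^j$ in $s_i$ by
$$
   \delta^{-j}e_{ij}=\zeta^j+O(\delta)\ .
$$
The equations $s_i(q_a,z_a)=0$ then depend holomorphically on $\delta$, and
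for $\delta=0$ they are the ones just solved. The implicit function theorem
gives solutions satisfying (ii), whose coefficients and points $\zeta_a$
tend to those above as $\delta\to0$.

It remains to prove (i) for small $\delta$. The coefficients of
$\zeta^{d-1}$ and $\zeta^{d-2}$ in the polynomial $s_i$ are
$$
   v_i=x_i-x_{i-1}\qquad\text{and}\qquad v_i'=-(d-1)x_{i-1}\ .
$$
For each $i$ the vectors $v_1,\dots,v_n,v_i'$ form a basis of $U$. The
section $e_{i,d-1}$ has a single zero $p_i$ different from $o$. The points
$p_i$ are distinct, because the $M_i$ are not isomorphic. Moreover
$e_{i,d-2}(p_i)\ne0$, because $M_i(-(d-2)o)$ has no base points.

The rank of $s$ can drop only at the $nd$ zeros of the minor
$\Phi=x_0\wedge s_1\wedge\dots\wedge s_n$. In the coordinate $\zeta$ this
minor tends to $\zeta^{n(d-1)}$. So $n(d-1)$ of its zeros tend to
$\zeta=0$, and there the polynomial solution has rank $n$. On $B$ the
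section $\delta^{n(d-1)}\Phi$ tends to $\prod e_{i,d-1}$, so the other $n$
zeros tend to $p_1,\dots,p_n$. At the zero near $p_i$, the line spanned by
$s_j$ tends to $\bbC v_j$ for $j\ne i$. Further,
$$
   \delta^{d-1}s_i=e_{i,d-1}\,(v_i+o(1))+\delta\,e_{i,d-2}\,(v_i'+o(1))
   +O(\delta^2)\ .
$$
Thus $s_i$ is non-zero at that point, and every limit of the line which it
spans lies in $\bbC v_i+\bbC v_i'$. So the rank is $n$ at these zeros as
well.
\end{proof}

\begin{lemma}\label{slice}
Let $n\ge0$ be an integer, and let $b>0$, $0<\eps<1$, $k$, $\nu$, $j_0$ be
real numbers. Let $R=\sum R_\beta(z)(y-1)^\beta$ be a non-zero element of
$\bbC[y_1,\dots,y_n,z^{\pm1}]$ whose monomials $y^\alpha z^j$ satisfy
\begin{equation}\label{simplex}
   0\le j-j_0-\sum_{i=1}^n\frac{b\alpha_i}{\eps^i}\le(k-|\alpha|)\,b\ .
\end{equation}
If $\ord_1R_\beta\ge(\nu-|\beta|)\,b/\eps^{n+1}$ for all $\beta$, then
$\nu\le k\eps$.
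\end{lemma}

\begin{proof}
For $n=0$ we have $\nu b/\eps\le\ord_1R\le kb$. For $n\ge1$ write
$R=(y_1-1)^aR'$, where $R''=R'|_{y_1=1}$ is not zero. Newton polytopes add
under multiplication. So if $y^\alpha z^j$ occurs in $R'$, then both
$y^\alpha z^j$ and $y_1^ay^\alpha z^j$ satisfy \eqref{simplex}. Put
$$
   \ell=j-j_0-\frac{ab}\eps-\sum_{i\ge2}\frac{b\alpha_i}{\eps^i},
   \qquad\alpha'=(\alpha_2,\dots,\alpha_n)\ .
$$
The lower bound for the second monomial says that
$\ell\ge b\alpha_1/\eps\ge0$. The upper bound for the first then gives
$$
   \ell+\frac{ab}\eps
   \le(k-|\alpha'|)\,b+(1-\eps)\frac{b\alpha_1}\eps
   \le(k-|\alpha'|)\,b+(1-\eps)\ell\ .
$$
Hence $0\le\ell\le(k-a/\eps-|\alpha'|)\,b/\eps$. So $R''$ satisfies the
hypotheses with $(n,b,k,\nu)$ replaced by
$(n-1,\,b/\eps,\,k-a/\eps,\,\nu-a)$. By induction $\nu-a\le k\eps-a$.
\end{proof}


\section{Extensions of Prym varieties}\label{sec ext}

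We now prove Theorem \ref{explicit}. Let $n,m,d,\eps$ be as in its
statement. Then \eqref{range} holds, and $m/(n+2)$ is even. Put
$\rho=d/m$, so that
\begin{equation}\label{rho}
   (n+1)\rho=\eps^{n+1}\ge0.98\,\eps\ .
\end{equation}

\medskip\noindent
\emph{The fibre.}
For $s\in\bbC$ with $s(s^4-1)\ne0$, let $G\to\bbP^1$ be the elliptic curve
branched over $\pm s$ and $\pm1/s$, with origin over $s$. Let $e$ and $e'$
be the half-periods over $-s$ and $1/s$. Translation by $e'$ induces the
map $x\mapsto1/x$ on $\bbP^1$. We set
$$
   F=G\quad\text{if }n=1,\qquad
   F=(G\times G)/\langle(e',e')\rangle\quad\text{if }n=2\ .
$$
Let $L_F$ be the $\bbQ$-divisor class on $F$ which pulls back to the product
principal polarization on $G^n$. Then
$$
   L_F^n=1\qquad\text{and}\qquad\eps(F,L_F)=1\ .
$$
Indeed, for $n=2$ the class $2(L_F-E)$ is the sum of the proper transforms
of the two axes, and it has degree zero on both. We single out $n+2$
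half-periods of $F$, namely $0,e,e'$ for $n=1$ and the images of
$\{0,e\}^2$ for $n=2$. Let $f_1=0,f_2,\dots,f_m$ be a list in which each of
them appears $m/(n+2)$ times.

\medskip\noindent
\emph{The base.}
Write a topological surface of genus two as a connected sum
$D=D_1\#D_2$ of two tori. Fix a double covering $C\to D$ which is branched
at $m$ points of $D_1$ and trivial over $D_2$. Then $C$ is the connected sum
of a double covering $C_1$ of $D_1$ and two copies of $D_2$. Accordingly the
anti-invariant part of $H_1(C,\bbZ)$ splits as
$$
   \Lambda=\Lambda_1\oplus\Lambda_2,\qquad
   \Lambda_1\subset H_1(C_1,\bbZ),\quad\Lambda_2\cong\bbZ^2\ .
$$
Each complex structure on $D$ gives a Prym variety $P=T_0P/\Lambda$. We
polarize it by $L_P=\frac d{2m+4}\Theta$, so that $L_P\cdot\iota(C)=d$.

Choose simple arcs in $D_1$ from the first branch point to the others,
disjoint except for their origin. For $a\ge2$ the preimage of the $a$-th arc
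is a loop with class $\delta_a\in\Lambda_1$, and we put $\delta_1=0$. For
distinct $a,a'\ge2$ the intersection number $\delta_a\cdot\delta_{a'}$ is
odd. Divide the indices into pairs $\{a,a'\}$ with $f_a=f_{a'}$, and define
a homomorphism $\chi_1:\Lambda_1\to F$ by
$$
   \chi_1(\lambda)=\sum_{\{a,a'\}}
   \bigl((\delta_a+\delta_{a'})\cdot\lambda\bigr)f_a\ .
$$
Since $\delta_a\cdot(c-\sigma c)=2\,\delta_a\cdot c$, we have
\begin{equation}\label{chi}
   \chi_1(\delta_a)=f_a,\qquad
   \chi_1(c-\sigma c)=0\quad\text{for }c\in H_1(C_1,\bbZ)\ .
\end{equation}

\medskip\noindent
\emph{The extension.}
For $\alpha\in\Hom(\Lambda_2,F)\cong F\times F$ put
$\chi=\chi_1\oplus\alpha$, and consider the complex torus
$$
   A_\alpha=(F\times T_0P)\big/
   \{\,(\chi(\lambda),\lambda)\mid\lambda\in\Lambda\,\}\ .
$$
It has a projection $\pi:A_\alpha\to P$ with kernel $F$. The constant forms
representing $L_F$ and $L_P$ define $(1,1)$-classes on $A_\alpha$, which we
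denote by the same letters. We put $L=L_F+L_P$. If $\alpha$ is torsion, then
$K=\chi(\Lambda)$ is finite and $A_\alpha\to(F/K)\times P$ is an isogeny. In
that case $A_\alpha$ is an abelian variety and $L$ is an ample
$\bbQ$-divisor class.

Consider $Z_\alpha=A_\alpha\times_PC$. This is a flat $F$-bundle over $C$
with monodromy $c\mapsto\chi(c-\sigma c)$, and $L^{n+1}=(n+1)d$ on it. The
map $Z_\alpha\to A_\alpha$ is an immersion which is injective outside the
preimage of $F$. We mark the $m$ points of $Z_\alpha$ which map to $0$. By
\eqref{chi} the bundle is trivial over $C_1$, and there the marked points
are $(f_a,w_a)$.

The theorem rests on the following two statements.

\begin{proposition}\label{exact}
Let $\alpha$ be torsion. If the pair consisting of $s$ and the complex
structure on the $m$-pointed surface $D$ is very general, then
$\mu(Z_\alpha,L)\le\eps$.
\end{proposition}

\begin{proposition}\label{approx}
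If $P$ is simple, then there is a torsion element $\alpha$ with
$$
   \eps(A_\alpha,\,L_F+0.99\,L_P)\ge0.994\,\eps\ .
$$
\end{proposition}

In the first proposition the parameter space is the product of the
universal covering of the domain of $s$ with Teichm\"uller space, over which
$\Lambda$ and the torsion of $F$ are constant.

\begin{proof}[Proof of Theorem \ref{explicit}]
There are only countably many torsion elements $\alpha$. So we can choose
$s$ and the complex structure such that $P$ is simple and the conclusion of
Proposition \ref{exact} holds for all of them. Then choose $\alpha$ by
Proposition \ref{approx}, and let $A=A_\alpha$. The image of $Z_\alpha$ has
multiplicity $m$ at the origin, so $(*)$ gives $\eps(A,L)\le\eps$.

Suppose that $L\cdot\Gamma<\eps\mult_0\Gamma$ for an irreducible curve
$\Gamma\subset A$. Subtracting the inequality
$(L_F+0.99\,L_P)\cdot\Gamma\ge0.994\,\eps\mult_0\Gamma$ and using
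\eqref{rho}, we find
$$
   \frac{L_P\cdot\Gamma}{\mult_0\Gamma}<0.6\,\eps<1.89\,\rho\ .
$$
Since $\eps(F,L_F)=1>\eps$, the curve $\Gamma$ does not lie in $F$. So
$V=\pi(\Gamma)$ is a curve, and
$\mult_0\Gamma\le\deg(\Gamma\to V)\cdot\mult_0V$. Hence
$$
   \frac{\Theta\cdot V}{\mult_0V}<1.89\,\Bigl(2+\frac4m\Bigr)<3.8\ ,
$$
and Theorem \ref{prym} shows that $V=\iota(C)$. Thus $\Gamma$ lifts
birationally to a curve on $Z_\alpha$, whose multiplicities at the marked
points add up to $\mult_0\Gamma$. By Proposition \ref{exact} and Lemma
\ref{nef} we get $L\cdot\Gamma\ge\eps\mult_0\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
If the assertion fails, then there is $t_0>\eps$ with
$\mu(Z_\alpha,L)\ge t_0$ for all values of the parameters. Let
$(B,z_1,\dots,z_m)$ be any $m$-pointed curve of genus one. We will show that
$\mu(\bbP^n\times B,L)\ge t_0$, contrary to Theorem \ref{nagata}. Fix
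$t<t_0$.

Identify $B$ with $D_1$ in such a way that the $z_a$ are the branch points.
Attach an elliptic curve $D_2$ at a further point, and smooth the node over
a disc. The double coverings form a smooth surface $\mathcal C$ over the
disc, whose central fibre consists of $C_1$ and two elliptic tails $D_2'$,
$D_2''$. The vanishing cycles are homologous to zero. So the bundles
$Z_\alpha$ extend to a flat $F$-bundle $\mathcal Z\to\mathcal C$, with a map
$\mathcal Z\to F/K$ and with $m$ marked sections over the disc. Over $C_1$
it is $F\times C_1$, with marked points $(f_a,w_a)$.

Represent $L$ on $\mathcal Z$ by a $\bbQ$-divisor from $F/K$ plus $d$ times
the section $w_1$ of $\mathcal C$. On each smooth fibre some $kL$ has a
non-zero section with multiplicities at least $kt$. One value of $k$ works
for uncountably many fibres, hence for all, and so do its multiples. The
bundle $\cO(D_2'+D_2'')$ is trivial on the smooth fibres. By semicontinuity,
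$kL+D_2'+D_2''$ has a non-zero section with these multiplicities on the
central fibre. This section vanishes over the tails, because there the
bundle has negative degree on the fibres of the map to $F/K$. So it is
non-zero on $F\times C_1$, where its class is $kL$ plus two fibres. Letting
$k\to\infty$ and $t\to t_0$, we get
$$
   \mu(F\times C_1,L)\ge t_0\qquad\text{for all }s\ .
$$

Take a divisor in $|kL|$ on $F\times C_1$ with multiplicities at least $kt$.
Pull it back to $G^n\times C_1$, and push it forward to
$(\bbP^1)^n\times B$. The last map is Galois of degree $2^{n+1}$, and at the
points in question it is given by squaring all local coordinates. So we
obtain a divisor in
$$
   |\cO(k',\dots,k')\boxtimes\cO_B(k'd\cdot z_1)|,\qquad k'=2^nk,
$$
with multiplicity at least $k't$ at the images of these points. For $n=1$
this is what we want.

Let $n=2$. The images have the form $(\pm s,\pm s,z_a)$, with each choice of
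signs occurring $m/4$ times. The divisor is invariant under
$(x_1,x_2)\mapsto(1/x_1,1/x_2)$, since it comes from $F$. After doubling it,
and $k'$ with it, we may assume that its equation is a combination of the
polynomials
$$
   x_1^ix_2^j+x_1^{k'-i}x_2^{k'-j},\qquad i,j\ge0,\quad i+j\le k',
$$
with coefficients in $H^0(\cO_B(k'd\cdot z_1))$. Here we list each
polynomial only once. The existence of such an equation is an algebraic
condition on $s$, so a single $k'$ works for all $s$. Substitute
$x_i=s\xi_i$, divide the displayed polynomial by $s^{i+j}$, and let $s\to0$.
The limits are linearly independent polynomials in $\xi_1,\xi_2$ of total
degree at most $k'$. A limit of normalized equations is therefore a non-zero
section of $k'L$ on $\bbP^2\times B$ with multiplicity at least $k't$ at the
points $(\pm1,\pm1,z_a)$. The four points $(\pm1,\pm1)$ are in linearly
general position, and the proof is complete.
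\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Put $\omega=L_F+0.99\,L_P$ and $t=0.994\,\eps$. We first take $\alpha$ as in
Lemma \ref{generic} below. We claim that
\begin{equation}\label{positive}
   \omega^{\dim W}\cdot W>t^{\dim W}\mult_0W
\end{equation}
for every irreducible analytic subvariety $W\subset A_\alpha$ of positive
dimension through $0$. For $W\subset F$ this follows from
$\eps(F,L_F)=1$. Otherwise $W=\pi^{-1}(V)$ with $r=\dim V\ge1$, and Corollary
\ref{subvar} gives
$$
   \frac{\omega^{n+r}\cdot W}{\mult_0W}
   =\binom{n+r}{r}\,0.99^r\,\frac{L_P^r\cdot V}{\mult_0V}
   \ge\prod_{i=1}^r\Bigl(\frac{n+i}{i}\cdot0.99\,v_i\Bigr),
$$
where $v_1=\rho$, $v_2=v_3=1.89\,\rho$, and $v_i=3.49\,\rho$ for $i\ge4$. The
first factor is $0.99\,\eps^{n+1}>t^{n+1}$. By \eqref{rho} the factors with
$i=2,3$ and with $i\ge4$ are, respectively, at least
$$
   \tfrac59\cdot0.99\cdot1.89\cdot0.98\,\eps>\eps
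   \qquad\text{and}\qquad
   \tfrac13\cdot0.99\cdot3.49\cdot0.98\,\eps>\eps\ .
$$
This proves \eqref{positive}.

So for $0<t'\le t$ the class $\omega-t'E$ has positive top self-intersection
on every subvariety of the blow-up of $A_\alpha$ at $0$. For small $t'$ it is
a K\"ahler class. By \cite[Theorem 0.1]{DP}, the K\"ahler cone of a compact
K\"ahler manifold is a connected component of the set of real
$(1,1)$-classes with this positivity property. Hence $\omega-tE$ is a
K\"ahler class.

Outside $E$, a K\"ahler form in this class can be written as
$\omega+dd^c\varphi$, with $\varphi$ smooth on $A_\alpha\setminus\{0\}$. For
$\alpha'$ near $\alpha$ choose diffeomorphisms $A_{\alpha'}\to A_\alpha$ which
depend smoothly on $\alpha'$, are the identity for $\alpha'=\alpha$, and are
the identity in linear coordinates on a fixed neighbourhood of $0$. Transport
$\varphi$ by these maps. Near $0$ the form $\omega+dd^c\varphi$ does not
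change. Elsewhere it stays positive for $\alpha'$ close to $\alpha$, by
compactness. So $\omega-tE$ is a K\"ahler class on the blow-up of
$A_{\alpha'}$ as well. Since torsion elements are dense in $F\times F$, the
proposition follows.
\end{proof}

\begin{lemma}\label{generic}
Suppose that $P$ is simple and that $\alpha$ is very general. Then every
irreducible analytic subvariety $W\subset A_\alpha$ through $0$ either lies
in $F$ or is the preimage of a subvariety of $P$.
\end{lemma}

\begin{proof}
We first show that a subtorus $A'\not\subset F$ must be all of $A_\alpha$.
Since $P$ is simple, $A'$ maps onto $P$. Let $F'$ be the identity component
of $A'\cap F$, and suppose that $F'\ne F$. Then $T_0A'/T_0F'$ is the graph
of a $\bbC$-linear map $\psi:T_0P\to T_0(F/F')$. For some even $l>0$, the
image of $\psi(\lambda)$ in $F/F'$ equals that of $\chi(\lambda)$ for all
$\lambda\in l\Lambda$. In particular $\psi$ maps $l\Lambda_1$ into the
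lattice of $F/F'$. Now $\Lambda_1$ has corank two. It spans $T_0P$ over
$\bbC$, as otherwise it would define an abelian subvariety of codimension
one. So there are only countably many possibilities for $(F',l,\psi)$. Each
of them prescribes $l\alpha$ modulo $F'$, and a very general $\alpha$
satisfies none of these conditions.

Let now $W\not\subset F$, so that $W$ generates $A_\alpha$. Let $S$ be the
identity component of the group of translations preserving $W$. By Ueno's
theorem \cite[Theorem 10.9]{Ueno} the quotient $W/S$ is projective. Hence so
is the torus $A_\alpha/S$ which it generates. If $S\ne A_\alpha$, then
$S\subset F$, and $F/S$ has a complementary abelian subvariety in
$A_\alpha/S$. The preimage of this complement is all of $A_\alpha$ by the
first part, so $S=F$. In both cases $W$ is invariant under $F$.
\end{proof}


\section{Principal polarizations}

The last ingredient is \cite[Theorem 1]{Bau}, which states that a very
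general polarized abelian variety $(A,L)$ of dimension $g$ and of any fixed
type satisfies $\eps(A,L)\ge\frac14\sqrt[g]{2L^g}$.

\begin{proposition}\label{principal}
Let $(A,L)$ be a polarized abelian variety. In every sufficiently large
dimension there is a principally polarized abelian variety $(X,\Theta)$ with
$\eps(X,\Theta)=\eps(A,L)$.
\end{proposition}

\begin{proof}
Let $(d_1,\dots,d_g)$ be the type of $L$. For $h\ge g$ take $(A',L')$ of
dimension $h$ and type $(1,\dots,1,d_1,\dots,d_g)$, such that its polarized
dual is very general. The kernels $K(L)$ and $K(L')$ of the two
polarizations admit an isomorphism which inverts the Weil pairing. Let $X$ be
the quotient of $A\times A'$ by its graph. Then $L\boxtimes L'$ descends to a
principal polarization $\Theta$ on $X$. The variety $A$ embeds in $X$ with
$\Theta|_A=L$, so $\eps(X,\Theta)\le\eps(A,L)$.

The quotient $A''=X/A=A'/K(L')$ is the dual of $A'$. The class $L'$ is the
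pullback of a rational multiple $L''$ of the dual polarization, and
$(L'')^h=h!/(d_1\cdots d_g)$. By Bauer's bound,
$\eps(A'',L'')\ge\eps(A,L)$ for all large $h$. The class $\Theta-L''$ is nef
on $X$, since it pulls back to $L$ on $A\times A'$. So an irreducible curve
$\Gamma\subset X$ through $0$ which does not lie in $A$ satisfies
$$
   \Theta\cdot\Gamma\ge L''\cdot\Gamma\ge\eps(A'',L'')\mult_0\Gamma
   \ge\eps(A,L)\mult_0\Gamma\ .
$$
This gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\sqrt[r]q$ is rational, take products of elliptic curves. Otherwise put
$n=r-1$, and choose a rational multiple $\eps$ of $\sqrt[r]q$ with
$0.99\le\eps<1$. Write $\eps^r/r=d/m$, where $m\ge10^4$ is divisible by $24$.
Theorem \ref{explicit} gives $(A,L)$ with $\eps(A,L)=\eps$. Now apply
Proposition \ref{principal} to an integral multiple of $L$.
\end{proof}


\end{document}
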